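\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{mathrsfs}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{indentfirst}

\newtheorem{teor}{Theorem}[section]
\newtheorem{lemma}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{corol}[teor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teor]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[teor]{Remark}
\newtheorem*{ex}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\ent}{\mathcal{O}}
\newcommand{\bs}{\backslash}
\newcommand{\A}{\mathscr{A}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\tG}{\mathtt{G}}
\newcommand{\tK}{\mathtt{K}}
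\numberwithin{equation}{section}
\newcommand\blfootnote[1]{\begingroup\renewcommand\thefootnote{}\footnote{#1}\addtocounter{footnote}{-1}\endgroup}

\begin{document}
\title{Limit multiplicities modulo $\ell$ for small representations of $GL(n,F)$ and its inner forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\small\noindent
Let $G=GL_m(D)/F^\times$, where $D$ is a central division algebra over a non-archimedean locally compact field $F$ of residue characteristic $p$. We bound the multiplicity with which an $\ell$-modular representation of $G$, $\ell\neq p$, embeds in the space of automorphic forms for a torsion-free cocompact lattice. The forms of Howe rank at most $r<\lfloor m/2\rfloor$ have density zero along every Benjamini--Schramm convergent sequence, uniformly in $\ell$, and there is a power saving for principal congruence subgroups. For Ramanujan lattices their dimension is at most the covolume raised to the power $r(m-r)/\lfloor m^2/4\rfloor$, up to logarithms. The same holds for the logarithm of the corresponding torsion. For $m\geq3$ we also prove that every irreducible representation of Gelfand--Kirillov dimension at most $\lfloor m^2/4\rfloor$ has sublinear multiplicity. For $m=3$ this covers all non-generic representations, which gives an asymptotic form of Ihara's lemma for every $\ell\ne p$.
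\end{abstract}

\blfootnote{\textbf{2020 Mathematics Subject Classification:}\quad 22E50, 22E40, 11F33, 20C08}
\blfootnote{\textbf{Keywords:}\quad Modular representations of $p$-adic groups, limit multiplicities, singular representations, Ramanujan complexes, Ihara's lemma.}

\section*{Introduction}
Let $F$ be a non-archimedean locally compact field of residue characteristic $p$, let $D$ be a central division algebra of finite dimension over $F$ and let $m\geq 2$. We put $G=GL_m(D)/F^\times$ and we fix a principal congruence subgroup $K$ of $G$. For a torsion-free cocompact lattice $\Gamma$ of $G$ and a field $R$ of characteristic different from $p$, let $\A_R(\Gamma)$ be the representation of $G$ on locally constant functions $\Gamma\bs G\rightarrow R$. Its $K$-invariants have dimension $N=|\Gamma\bs G/K|$, which is proportional to the covolume of $\Gamma$.

\smallskip
Our aim is to show that small representations of $G$ occupy a negligible part of $\A_R(\Gamma)$, whatever the characteristic of $R$. We measure size in two ways. The first is the rank of Howe \cite{Howe,Sca}, an integer between $0$ and $\lfloor m/2\rfloor$ (definition \ref{defrank}). Let $\A^r_R(\Gamma)$ be the largest subrepresentation of rank at most $r$, where $r<\lfloor m/2\rfloor$. In theorem \ref{teorsing} and corollary \ref{corolsing} we prove that $\dim\A^r_R(\Gamma)^K$ is $o(N)$ along every Benjamini--Schramm convergent sequence, that it is $O(N^{1-\eta})$ with $\eta>0$ for principal congruence subgroups, and that for Ramanujan lattices
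\[\dim_R\A^r_R(\Gamma)^K\ll N^{\theta}(\log 2N)^C,\qquad \theta=\frac{r(m-r)}{\lfloor m^2/4\rfloor}.\]
No constant depends on $R$. The second measure is the growth of fixed vectors. In theorem \ref{teorcrit} we prove that, for $m\ge3$, an irreducible representation $\pi$ of Gelfand--Kirillov dimension at most $\lfloor m^2/4\rfloor$ satisfies
\[\dim_R\Hom_G(\pi,\A_R(\Gamma))=o(N)\]
along every Benjamini--Schramm convergent sequence. This applies to the subquotients of every representation induced from a character of a maximal parabolic subgroup. For $m=3$ it applies to every non-generic irreducible representation (corollary \ref{corolcrit}).

\smallskip
The relations behind the first result are defined over $\Z[1/p]$, so we can also treat all primes at once. We bound the torsion in the $\Gamma$-coinvariants of a representation of small rank. For Ramanujan lattices this gives
\[\sum_{\ell\neq p}\big(\dim\A^r_{\F_\ell}(\Gamma)^K-\dim\A^r_{\Q}(\Gamma)^K\big)\log\ell\ll N^{\theta}(\log 2N)^{C+2}.\]

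\smallskip
The local theory of $\ell$-modular representations was developed largely to study congruences between automorphic forms. When $K$ is the first congruence subgroup, Chinello \cite{Chi} presents the Hecke algebra of level $K$ by generators and relations and identifies its modules with the level-$0$ representations. The spaces $\A_R(\Gamma)^K$ are the modules of arithmetic interest, and one wants to know which simple modules they contain. The main prediction is the generalization of Ihara's lemma proposed by Clozel, Harris and Taylor \cite{CHT}: for definite unitary groups, away from Eisenstein ideals, every irreducible subrepresentation should be generic. Yang \cite{Yang} proves it for banal $\ell$ under further conditions, and discusses earlier work of Boyer.

For $R=\C$ the asymptotic form of this question is the limit multiplicity problem \cite{DW,ABBGNRS,GL}, whose quantitative version is the density hypothesis of Sarnak and Xue \cite{SX,GK}. Those methods rely on positivity. In characteristic $\ell$ there are bounds in $\ell$-adic analytic towers \cite{CE}, and there are vanishing theorems for the growth of homology, below the rank for non-uniform lattices \cite{ABFG} and in degree one in general \cite{FMW,Slu}. We know of no earlier result of the kind proved here, for infinite-dimensional non-cuspidal representations modulo $\ell$ and arbitrary cocompact lattices.

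\smallskip
The idea is to replace positivity by a count of linear relations. Let $U$ be the unipotent radical of the parabolic subgroup of type $(\lfloor m/2\rfloor,\lceil m/2\rceil)$, which is abelian. A form of small rank, restricted to an orbit of a large compact subgroup of $U$, has few non-zero Fourier coefficients. It is therefore determined there by few values. Translates of this orbit cover $\Gamma\bs G/K$ evenly, so the local saving becomes a global one. For Ramanujan lattices the orbit may be taken as large as the whole quotient. The only operator whose norm we need is a power of one of the diagonal generators $f_{\tau_i}$ of \cite{Chi}. At Gelfand--Kirillov dimension exactly $\lfloor m^2/4\rfloor$ a single orbit may give no saving, and we obtain one by superposing many orbits whose frequencies overlap.

The passage from local to global is a linear form of Shearer's inequality \cite{CFGS}. Sparse random coverings, together with a determinant bound for torsion, are used for the first homology group in \cite{Slu}. That higher rank yields a polynomial gain over exponential volume growth is also the mechanism of \cite{FMW,Slu}.

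\smallskip
We do not obtain a complete limit multiplicity formula modulo $\ell$. Generic representations are not treated, nor are all non-generic ones when $m\geq4$. Our bounds concern subrepresentations and say nothing about Jordan--H\"older multiplicities.

\smallskip
Section 1 proves two counting results for an arbitrary unimodular locally profinite group. Section 2 specializes to $G$: we define the rank, produce the relations (proposition \ref{proprel}), estimate the size of translates (lemmas \ref{lemmathin} and \ref{lemmaram}) and deduce the two theorems. Section 3 gives a consequence which is not asymptotic: on a division algebra of odd prime degree different from $p$ over a function field, a form of small rank at one split place is non-generic at all the others (corollary \ref{corolglobal}).

\subsection*{Notations}
We write $\Lambda=\Z[1/p]$. All representations other than $L^2$-spaces are smooth. The linear span of a set of vectors $Z$ is $\langle Z\rangle$, and the torsion subgroup of a $\Lambda$-module $M$ is $M_\tors$. We write $A\ll B$ if $A\leq CB$ for a constant $C$. In section 2 such constants depend only on $G$ and $K$, unless a further dependence is indicated.

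\section{Automorphic forms for a generic group}
In this section $\tG$ is a second countable unimodular locally profinite group, $\tK$ is a compact open subgroup and $\mu$ is the Haar measure with $\mu(\tK)=1$.

\begin{defin}
A \emph{lattice} is a discrete, cocompact and torsion-free subgroup $\Gamma$ of $\tG$. We put $X=\Gamma\bs\tG/\tK$ and $N=|X|$. For a commutative ring $R$ we denote by $\A_R(\Gamma)$ the space of locally constant functions $\Gamma\bs\tG\to R$, with $\tG$ acting by right translation. A sequence of lattices is \emph{BS-convergent} if, for every compact $C\subset\tG$, the points $\Gamma g$ such that $g^{-1}\Gamma g\cap C\not\subset\{1\}$ form a subset of $\Gamma\bs\tG$ of measure $o(N)$.
\end{defin}

The group $\Gamma$ acts freely on $\tG/\tK$. Hence every point of $X$, seen as a subset of $\Gamma\bs\tG$, has measure $1$, and $\mu(\Gamma\bs \tG)=N$. We have $\A_R(\Gamma)^{\tK}=R^X$. If $\pi$ is a representation over $\Lambda$ with coinvariants $\pi_\Gamma$ and $R$ is a $\Lambda$-algebra, Frobenius reciprocity gives
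\begin{equation}\label{eqfrob}
\Hom_{\tG}(\pi,\A_R(\Gamma))=\Hom_\Lambda(\pi_\Gamma,R).
\end{equation}

Let $S$ be a finite non-empty subset of $\tG/\tK$, with inverse image $\widetilde S\subset\tG$. Every $x\in\Gamma\bs\tG$ defines a map $s\mapsto xs$ from $S$ to $X$, whose image $xS$ we call a \emph{translate} of $S$. For $y\in X$ and $L>0$ we put
\[c_S(y)=\mu\big(\{x\in\Gamma\bs\tG\,|\,y\in xS\}\big),\qquad E_S(L)=\big|\{y\in X\,|\,c_S(y)<L\}\big|.\]

\begin{lemma}\label{lemmac}
If $y=\Gamma g\tK$ and $g^{-1}\Gamma g\cap\widetilde S^{-1}\widetilde S=\{1\}$, then $c_S(y)=|S|$.
\end{lemma}
\begin{proof}
The set of $x$ with $y\in xS$ is the image of $g\widetilde S^{-1}$ in $\Gamma\bs\tG$. By hypothesis $g\widetilde S^{-1}$ maps injectively, and its measure is $|S|$ because $\tG$ is unimodular.
\end{proof}

\begin{prop}\label{propdim}
Let $R$ be any field and let $W$ be a subspace of $R^X$ whose restriction to every translate of $S$ has dimension at most $\rho$. Then for every $L>0$ we have
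\[\dim W\leq E_S(L)+\rho N/L.\]
\end{prop}
\begin{proof}
The evaluations at the points of $X$ span the dual of $W$. Choose $Y\subset X$ such that the evaluations at the points of $Y$ form a basis. Then $|Y\cap xS|\leq\rho$ for every $x$. Integrating over $\Gamma\bs\tG$ we get $\sum_{y\in Y}c_S(y)\leq\rho N$. Hence at most $\rho N/L$ points of $Y$ satisfy $c_S(y)\geq L$.
\end{proof}

\begin{corol}\label{coroldim}
Let $\pi$ be a representation over a field $R$, generated by $v\in\pi^{\tK}$. Then
\[\dim\Hom_{\tG}(\pi,\A_R(\Gamma))\leq E_S(L)+\dim\langle Sv\rangle\, N/L.\]
If $\inf_S\dim\langle Sv\rangle/|S|=0$, the left hand side is $o(N)$ along every BS-convergent sequence.
\end{corol}
\begin{proof}
The map $\varphi\mapsto\varphi(v)$ embeds the space of homomorphisms in $R^X$. The function $s\mapsto\varphi(v)(xs)=\varphi(sv)(x)$ on $S$ comes from a linear form on $\langle Sv\rangle$, so proposition \ref{propdim} applies with $\rho=\dim\langle Sv\rangle$. For the last assertion take $L=|S|$. By lemma \ref{lemmac} we have $E_S(|S|)=o(N)$ for every fixed $S$.
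\end{proof}

We now turn to torsion. The $\ell^1$-norm of an integral vector is the sum of the absolute values of its coordinates.

\begin{prop}\label{proptors}
Let $\pi$ be a representation over $\Lambda$, generated by $v\in\pi^{\tK}$, and let $B\geq2$ and $\rho\geq1$. We make two assumptions.
\begin{enumerate}[$(i)$]
\item The kernel of the map $\Lambda[\tG/\tK]\to\pi$, $z\mapsto zv$, is generated as a representation by elements of $\Z[\tG/\tK]$ of $\ell^1$-norm at most $B$.
\item There is a linear map $\phi:\Lambda[S]\to\Lambda^\rho$ with $\phi(S)\subset\{0,1\}^\rho$ such that $zv=0$ for all $z\in\ker\phi$.
\end{enumerate}
Then for all $L>0$ and $h\geq1$ we have
\[\log|(\pi_\Gamma)_\tors|\leq\big(E_S(L)+Ne^{-h}+2h\rho N/L\big)\log(B\sqrt\rho).\]
\end{prop}
\begin{proof}
If $L>N$ then $E_S(L)=N$, and we put $k=0$. Otherwise we put $k=\lceil hN/L\rceil\leq 2hN/L$. Choose $x_1,\dots,x_k$ independently and uniformly in $\Gamma\bs\tG$. A point $y$ with $c_S(y)\geq L$ lies in no $x_iS$ with probability at most $(1-L/N)^k\leq e^{-h}$. So we can fix the $x_i$ in such a way that $Y=X\setminus\bigcup_i x_iS$ has at most $E_S(L)+Ne^{-h}$ elements.

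The set $Z=(\{1,\dots,k\}\times S)\sqcup Y$ surjects onto $X$, which gives surjections $\Lambda[Z]\to\Lambda[X]\to\pi_\Gamma$. The kernel of the first is generated by differences of two elements of $Z$. By $(i)$, the kernel of the second is generated by integral vectors of $\ell^1$-norm at most $B$, and these lift to $\Z[Z]$ with the same norm. Hence the kernel $\mathcal N$ of $\Lambda[Z]\to\pi_\Gamma$ is generated by integral vectors of $\ell^1$-norm at most $B$.

Let $g=k\rho+|Y|$ and let $\Phi:\Lambda[Z]\to\Lambda^g$ be the direct sum of $k$ copies of $\phi$ and of the identity of $\Lambda[Y]$. By $(ii)$ we have $\ker\Phi\subset\mathcal N$, so $\pi_\Gamma$ embeds in $\Lambda^g/\Phi(\mathcal N)$. The module $\Phi(\mathcal N)$ is generated by integral vectors of euclidean norm at most $B\sqrt\rho$. The order of the torsion of $\Lambda^g/\Phi(\mathcal N)$ divides any non-zero minor of maximal size of the matrix of these vectors. By Hadamard's inequality it is at most $(B\sqrt\rho)^g$.
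\end{proof}

\section{The group $GL_m(D)/F^\times$}
In this section we apply the previous results to $G=GL_m(D)/F^\times$. Let $\ent$ be the ring of integers of $D$, let $\varpi$ be a uniformizer, $\wp=\varpi\ent$ and $q=|\ent/\wp|$. We denote by $K^0$ the image of $GL_m(\ent)$ in $G$ and by $K^j$, for $j\geq1$, the image of $1+M_m(\wp^j)$. We fix $n\geq1$ and we put
\[K=K^n,\qquad a=\lfloor m/2\rfloor,\qquad b=m-a,\]
so that $ab=\lfloor m^2/4\rfloor$. Changing $n$ multiplies $N$ by a constant.

Let $P=MU$ be the upper block triangular parabolic subgroup of type $(a,b)$ and let $U^-$ be the opposite of $U$. We identify $U$ with the additive group $M_{a,b}(D)$. For $t\geq0$ we put
\[U_t=M_{a,b}(\wp^{n-t}),\qquad S_t=U_tK/K.\]
Then $U_0=U\cap K$ and $|S_t|=[U_t:U_0]=q^{abt}$. Let $\tau$ be the block diagonal matrix with blocks $1$ and $\varpi$, of sizes $a$ and $b$. Conjugation by $\tau$ carries $U_t$ onto $U_{t+1}$, preserves $M\cap K^j$ and carries $U^-\cap K^j$ into itself. Each $K^j$ with $j\geq1$ is the product of its intersections with $U$, $M$ and $U^-$.

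\subsection{Rank}
We first recall the notion of rank, in a form which makes sense over $\Lambda$.

Fix a non-trivial character $\psi:F\to\C^\times$. Its values lie in the group $\mu_{p^\infty}$ of roots of unity of $p$-power order. The characters of $U$ are the maps $\psi_\xi(x)=\psi(\mathrm{trd}(\xi x))$ with $\xi\in\fU=M_{b,a}(D)$, where $\mathrm{trd}$ is the reduced trace. The annihilator of $U_t$ is $\fU_t=M_{b,a}(\wp^{c+t})$, for an integer $c$ which does not depend on $t$.

For a compact open subset $\Omega$ of $\fU$, let $e_\Omega$ be the locally constant compactly supported measure on $U$ such that $\int\psi_\xi\,de_\Omega$ is $1$ for $\xi\in\Omega$ and $0$ otherwise. It takes values in $\Lambda[\mu_{p^\infty}]$. A Galois automorphism of this ring replaces $\psi(x)$ by $\psi(ux)$ for a unit $u$ of $F$. Hence $e_\Omega$ takes values in $\Lambda$ if $\Omega$ is stable under the units of $F$. In that case we call $\Omega$ \emph{rational}.

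\begin{defin}\label{defrank}
A representation $V$ of $G$ over a $\Lambda$-algebra has \emph{rank at most $r$} if $e_\Omega V=0$ for every rational $\Omega$ consisting of matrices of rank greater than $r$. We denote by $\A_R^r(\Gamma)$ the largest subrepresentation of $\A_R(\Gamma)$ of rank at most $r$.
\end{defin}

The condition passes to subquotients and to sums. Every representation has rank at most $a$, and those of rank at most $a-1$ are called \emph{singular}.

\begin{ex}
Let $Q$ be the stabilizer of a subspace $E_0$ of codimension $r$ in $D^m$. Let $V$ be induced from the tensor product of a character of $GL(E_0)$ and an arbitrary representation of $GL(D^m/E_0)$. Then $V$ has rank at most $r$. Indeed, let $f\in V$ and $g\in G$, and put $E=g^{-1}E_0\cap D^a$, which has codimension at most $r$ in $D^a$. Let $U_E$ be the group of $x\in U$ with image in $E$. Then $gU_Eg^{-1}$ acts unipotently on $E_0$ and trivially on $D^m/E_0$, so the function $x\mapsto f(gx)$ on $U$ is $U_E$-invariant. If $\psi_\xi$ is trivial on $U_E$, then $\xi$ vanishes on $E$ and has rank at most $r$. So for $\Omega$ as in the definition, the image of $e_\Omega$ on $U/U_E$ is zero and $(e_\Omega f)(g)=0$.
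\end{ex}

\begin{rmk}\label{rmkuniv}
Let $\mathscr U_r$ be the quotient of $\Lambda[G/K]$ by the subrepresentation generated by the images of the $e_\Omega$ of definition \ref{defrank}. It has rank at most $r$ and it is generated by a $K$-fixed vector. By (\ref{eqfrob}) we have
\[\A^r_R(\Gamma)^K=\Hom_G(\mathscr U_r,\A_R(\Gamma))=\Hom_\Lambda((\mathscr U_r)_\Gamma,R)\]
for every $\Lambda$-algebra $R$.
\end{rmk}

\subsection{Relations}
We now show that, in a singular representation, the translates of a vector by $S_t$ satisfy many relations. We fix $r$ with $0\leq r<a$ and we put $\rho_t=\binom br q^{r(m-r)t}$.

\begin{prop}\label{proprel}
For every $t\geq1$ there is a linear map $\phi_t:\Lambda[S_t]\to\Lambda^{\rho_t}$ with $\phi_t(S_t)\subset\{0,1\}^{\rho_t}$ and with the following property. If $V$ has rank at most $r$, if $v\in V^K$ and if $z\in\ker\phi_t$, then $zv=0$.
\end{prop}
\begin{proof}
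We identify $S_t$ with the group $A=U_t/U_0$. Its dual is $\fU_0/\fU_t$, which we identify with $M_{b,a}(\ent/\wp^t)$ by right multiplication by $\varpi^{-c}$. This operation preserves the rank.

Let $\mathcal L$ be the set of free direct summands of rank $r$ of the right module $(\ent/\wp^t)^b$. Each of them is a graph over some set of $r$ coordinates, so $|\mathcal L|\leq\binom brq^{r(b-r)t}$. For $L\in\mathcal L$, the matrices whose columns lie in $L$ form a group of order $q^{rat}$. Let $H_L\subset A$ be its annihilator. We define $\phi_t$ as the natural map
\[\Lambda[A]\longrightarrow\bigoplus_{L\in\mathcal L}\Lambda[A/H_L].\]
The target is free of rank $|\mathcal L|q^{rat}\leq\rho_t$, and we complete it with zero coordinates.

Let $\Omega$ be the union of the cosets of $\fU_t$ in $\fU_0$ which contain no matrix of rank at most $r$. It is rational. The measure $e_\Omega$ is supported on $U_t$ and invariant under $U_0$, so it defines an element $\varepsilon\in\Lambda[A]$. We have $\varepsilon v=0$.

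The columns of an integral matrix of rank at most $r$ lie in a direct summand of rank $r$ of $\ent^b$. Hence, if $\xi\in\fU_0\setminus\Omega$, the character $\psi_\xi$ of $A$ is trivial on some $H_L$, and so it vanishes on $\ker\phi_t$. For $z\in\ker\phi_t$ it follows that $z$ and $z\varepsilon$ have the same image under every character of $A$. Thus $z=z\varepsilon$ and $zv=0$.
\end{proof}

\subsection{Translates}
In this paragraph we bound $c_{S_t}$ from below, first for an arbitrary lattice and then for a Ramanujan lattice.

For a matrix $g$ let $\|g\|$ be the largest absolute value of its entries, normalized by $|\varpi|=q^{-1}$. The function $\beta(g)=\log_q(\|g\|\,\|g^{-1}\|)$ is defined on $G$. It is proper, subadditive, bi-invariant under $K^0$, and $\beta(g^{-1})=\beta(g)$. We denote by $X_{\leq t}$ the set of points $\Gamma gK$ of $X$ such that $\beta(g^{-1}\gamma g)\leq t$ for some $\gamma\in\Gamma\setminus\{1\}$. A sequence of lattices is BS-convergent if and only if $|X_{\leq t}|=o(N)$ for every $t$.

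\begin{lemma}\label{lemmathin}
We have $E_{S_t}(q^{abt})\leq|X_{\leq2t}|$.
\end{lemma}
\begin{proof}
Since $U_t$ is a group, $\widetilde S_t^{-1}\widetilde S_t=KU_tK$, and $\beta\leq2t$ on this set. We conclude by lemma \ref{lemmac}.
\end{proof}

\begin{rmk}\label{rmkcong}
Let $\Gamma_0$ be a lattice which embeds in $GL_k(\mathfrak o)$, where $\mathfrak o$ is a ring of $S$-integers of a global field. Let $\Gamma$ be the kernel of its reduction modulo a non-zero ideal $\mathfrak n$. Then $X_{\leq t}$ is empty for $t\leq\eta_0\log N-C_0$, where $\eta_0>0$ and $C_0$ do not depend on $\mathfrak n$. Indeed, $\Gamma$ is normal in the cocompact group $\Gamma_0$. So if $X_{\leq t}\neq\emptyset$, then $\Gamma$ contains some $\gamma\neq1$ of word length $O(t+1)$ in $\Gamma_0$. A non-zero entry of $\gamma-1$ lies in $\mathfrak n$ and has logarithmic height $O(t+1)$. Hence $\log|\mathfrak o/\mathfrak n|=O(t+1)$, while $[\Gamma_0:\Gamma]\leq|\mathfrak o/\mathfrak n|^{k^2}$.

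If $m\geq3$ and $F$ has characteristic $0$, every sequence of pairwise non-conjugate lattices is BS-convergent \cite{GL}.
\end{rmk}

\begin{defin}
A lattice $\Gamma$ is \emph{Ramanujan} if every irreducible constituent of $L^2(\Gamma\bs G)$ is tempered or of dimension one.
\end{defin}

The quotients of the building by such lattices are Ramanujan complexes \cite{LSV}. Examples are recalled in section 3.

\begin{lemma}\label{lemmaram}
There is a constant $C$ such that, for every Ramanujan lattice, every $y\in X$ and every $t\geq1$,
\[c_{S_t}(y)^{-1}\ll N^{-1}+t^Cq^{-abt}.\]
\end{lemma}
\begin{proof}
For a compact subgroup $H$ let $e_H$ be the orthogonal projection of $L^2(\Gamma\bs G)$ onto the $H$-invariants. Let $f$ be the characteristic function of $y$. The function $e_{U_t}f$ is non-negative, has integral $1$, and its support has measure $c_{S_t}(y)$. By the Cauchy--Schwarz inequality, $c_{S_t}(y)^{-1}\leq\|e_{U_t}f\|^2$.

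Write $f=f_1+f_0$, where $f_1$ is the projection onto the constituents of dimension one. Only finitely many characters of $G$ are trivial on $K$, and each contributes at most $1/N$ to $\|f_1\|^2$. Hence $\|f_1\|^2\ll N^{-1}$.

The vector $\tau^{-t}f_0$ is fixed by $M\cap K$ and by $U^-\cap K$. Therefore
\[\|e_{U_t}f_0\|=\|e_{U_0}\tau^{-t}f_0\|=\|e_K\tau^{-t}f_0\|.\]
For $K$-fixed unit vectors $w,w'$ of a tempered representation we have $|\langle gw,w'\rangle|\ll\Xi(g)$, where $\Xi$ is the Harish-Chandra function \cite[Theorem 2]{CHH}. Moreover $\Xi(\tau^{-t})\ll t^{C/2}q^{-abt/2}$ for some $C$, by \cite[Lemme II.1.1]{Wal}. Since $\|f_0\|\leq1$ we obtain $\|e_{U_t}f_0\|^2\ll t^Cq^{-abt}$.
\end{proof}

\subsection{Singular representations}
We can now prove the first theorem. We keep $0\leq r<a$ and we put
\[\kappa=ab-r(m-r)=(a-r)(b-r)>0,\qquad\theta=\frac{r(m-r)}{ab}<1.\]

\begin{teor}\label{teorsing}
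Let $R$ be a field of characteristic different from $p$. Let $\pi$ be a representation over $\Lambda$ of rank at most $r$, generated by a $K$-fixed vector.
\begin{enumerate}[$(a)$]
\item For every lattice $\Gamma$ and every $t\geq1$ we have
\[\dim\A^r_R(\Gamma)^K\leq|X_{\leq2t}|+\binom brq^{-\kappa t}N,\qquad
\log|(\pi_\Gamma)_\tors|\ll_\pi t\,|X_{\leq2t}|+t^2q^{-\kappa t}N.\]
\item For every Ramanujan lattice $\Gamma$ we have, with $C$ as in lemma \ref{lemmaram},
\[\dim\A^r_R(\Gamma)^K\ll N^\theta(\log2N)^C,\qquad
\log|(\pi_\Gamma)_\tors|\ll_\pi N^\theta(\log2N)^{C+2}.\]
\end{enumerate}
\end{teor}
\begin{proof}
Let $f\in\A^r_R(\Gamma)^K$ and $x\in\Gamma\bs G$. By proposition \ref{proprel}, the $\Lambda$-linear map $z\mapsto(zf)(x)$ on $\Lambda[S_t]$ factors through the image of $\phi_t$, which is free of rank at most $\rho_t$. So the restriction of $\A^r_R(\Gamma)^K$ to $xS_t$ has dimension at most $\rho_t$, and proposition \ref{propdim} applies.

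Proposition \ref{proptors} applies to $\pi$ as well. Assumption $(ii)$ is proposition \ref{proprel}. Every subrepresentation of a finitely generated representation of $G$ over $\Lambda$ is finitely generated, by \cite{DHKM} together with \cite{Dat}. This gives assumption $(i)$, with $B$ depending only on $\pi$. We note that $\log(B\sqrt{\rho_t})\ll_\pi t$.

To prove $(a)$ we take $L=q^{abt}$ and $h=1+\kappa t\log q$. Then $\rho_t/L=\binom brq^{-\kappa t}$, and we conclude by lemma \ref{lemmathin}.

To prove $(b)$ we take the smallest $t\geq1$ such that $q^{abt}\geq N$. Then $t\ll\log2N$ and $\rho_t\ll N^\theta$. By lemma \ref{lemmaram} there is $L>0$ with $E_{S_t}(L)=0$ and $N/L\ll t^C$. We conclude by taking $h=1+\log N$.
\end{proof}

The dimension of $\A^r_{\F_\ell}(\Gamma)^K$ is at least that of $\A^r_\Q(\Gamma)^K$, by remark \ref{rmkuniv}. We measure the total excess by
\[T_r(\Gamma)=\sum_{\ell\neq p}\big(\dim\A^r_{\F_\ell}(\Gamma)^K-\dim\A^r_\Q(\Gamma)^K\big)\log\ell.\]

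\begin{corol}\label{corolsing}
Uniformly in the field $R$ of characteristic different from $p$, the quantities $\dim\A^r_R(\Gamma)^K$ and $T_r(\Gamma)$ are
\begin{enumerate}[$(a)$]
\item $o(N)$ along every BS-convergent sequence;
\item $O(N^{1-\eta})$, for some $\eta>0$, for the congruence subgroups of remark \ref{rmkcong};
\item $O(N^\theta(\log2N)^{C+2})$ for Ramanujan lattices.
\end{enumerate}
\end{corol}
\begin{proof}
By remark \ref{rmkuniv} we have $T_r(\Gamma)\leq\log|((\mathscr U_r)_\Gamma)_\tors|$, so we apply theorem \ref{teorsing} to $\pi=\mathscr U_r$. For $(a)$ we pass to the limit with $t$ fixed and then let $t$ grow. For $(b)$ we take $t$ to be a small multiple of $\log N$. Point $(c)$ is theorem \ref{teorsing}$(b)$.
\end{proof}

\subsection{Representations of critical growth}
In this paragraph we reach the exponent $ab$ itself. We fix a field $R$ of characteristic different from $p$ and a representation $\pi$ over $R$, generated by $v\in\pi^K$, such that
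\begin{equation}\label{eqgrowth}
\dim\pi^{K^j}\ll_\pi q^{abj}\qquad\text{for all } j\geq1.
\end{equation}
By corollary \ref{coroldim}, we must find sets $S$ for which $\dim\langle Sv\rangle/|S|$ is small. When $m$ is odd, balls suffice.

\begin{lemma}\label{lemmaodd}
Let $m$ be odd and let $S=\{g\in G\,|\,\beta(g)\leq t\}/K$. Then $\dim\langle Sv\rangle\ll_\pi|S|/(t+1)$.
\end{lemma}
\begin{proof}
If $\beta(g)\leq t$ then $g^{-1}K^{n+t}g\subset K$. Hence $\langle Sv\rangle\subset\pi^{K^{n+t}}$, which has dimension $\ll_\pi q^{abt}$. For $0\leq j\leq t$ let $\lambda=(t,\dots,t,j,0,\dots,0)$, where $t$ and $0$ are each repeated $a$ times. The diagonal matrices $\varpi^\lambda$ satisfy $\beta(\varpi^\lambda)=t$ and lie in $t+1$ distinct double cosets of $K^0$. The double coset of $\varpi^\lambda$ contains at least $q^{\sum_{i<i'}(\lambda_i-\lambda_{i'})}=q^{abt}$ left cosets of $K^0$. So $|S|\geq(t+1)q^{abt}$.
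\end{proof}

When $m$ is even, a ball has only $O(q^{abt})$ elements and we need other sets. Extension of scalars changes neither (\ref{eqgrowth}) nor $\dim\langle Sv\rangle$. So in the next three lemmas we assume that $R$ is algebraically closed, and we regard $\psi$ as a character with values in $R^\times$. For $\xi\in\fU$ let $\pi_\xi$ be the largest quotient of $\pi$ on which $U$ acts by $\psi_\xi$. We normalize the Haar measure of $\fU$ by $\vol(\fU_0)=1$.

\begin{lemma}\label{lemmalimit}
Let $W$ be a finite-dimensional subspace of $\pi^{U_0}$ and let $d_W(\xi)$ be the dimension of its image in $\pi_\xi$. Then
\[\lim_{t\to\infty}q^{-abt}\dim\langle U_tW\rangle=\int_{\fU_0}d_W(\xi)\,d\xi.\]
\end{lemma}
\begin{proof}
Let $e_{t,\xi}$ be the projection onto the $\psi_\xi$-eigenspace of the pro-$p$-group $U_t$. Then $\langle U_tW\rangle$ is the direct sum of the spaces $e_{t,\xi}W$ for $\xi\in\fU_0/\fU_t$. So $q^{-abt}\dim\langle U_tW\rangle$ is the integral of $\dim e_{t,\xi}W$ over $\fU_0$. The kernel of $\pi\to\pi_\xi$ is the increasing union of the kernels of the $e_{t,\xi}$. Hence $\dim e_{t,\xi}W$ decreases to $d_W(\xi)$, and we conclude by dominated convergence.
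\end{proof}

The group $M$ acts transitively on the matrices of rank $a$, whose complement in $\fU$ has measure zero. So $\dim\pi_\xi$ has the same value for almost all $\xi$. We denote it by $d_\pi$.

\begin{lemma}\label{lemmafinite}
The number $d_\pi$ is finite.
\end{lemma}
\begin{proof}
Let $W$ be as in lemma \ref{lemmalimit}, and choose $l\geq1$ such that $K^l$ fixes $W$. The space $\tau^{-t}W$ is fixed by $U\cap K^{n+t}$, by $M\cap K^l$ and by $U^-\cap K^l$. For $t\geq l$ it is therefore fixed by $K^{n+t}$, which is normalized by $U_0$. We obtain
\[\tau^{-t}\langle U_tW\rangle=\langle U_0\tau^{-t}W\rangle\subset\pi^{K^{n+t}}.\]
By (\ref{eqgrowth}) and lemma \ref{lemmalimit}, the integral of $d_W$ over $\fU_0$ is bounded independently of $W$. The space $\pi^{U_0}$ has countable dimension and surjects onto $\pi_\xi$ for every $\xi\in\fU_0$. Letting $W$ increase to $\pi^{U_0}$, we conclude by monotone convergence.
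\end{proof}

\begin{lemma}\label{lemmaeven}
If $m$ is even and $m\geq4$, then $\inf_S\dim\langle Sv\rangle/|S|=0$.
\end{lemma}
\begin{proof}
Here $a=b\geq2$. For $j\geq0$ let $\mathcal K_j\subset M_a(\ent)$ be the set of matrices obtained from the identity by replacing its first row by $(\varpi^j,x_2,\dots,x_a)$, where each $x_i$ runs through representatives of $\ent/\wp^j$. Let $\mathcal H_j$ be the set of their transposes. Both sets have $q^{(a-1)j}$ elements. The elements of $\bigcup_j\mathcal K_j$ have pairwise distinct column lattices, and those of $\bigcup_j\mathcal H_j$ have pairwise distinct row lattices.

Fix $J\geq1$ and let $\mathcal G\subset M$ be the set of block diagonal elements
\[g=\mathrm{diag}(h^{-1},k),\qquad k\in\mathcal K_j,\quad h\in\mathcal H_{J-j},\quad 0\leq j\leq J.\]
These $(J+1)q^{(a-1)J}$ elements lie in distinct classes of $M/(M\cap K)$. Indeed, each $k$ is integral and has an entry equal to $1$, so a scalar relating two of them must be a unit. Their classes then determine the column lattice of $k$ and the row lattice of $h$.

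The group $gU_0g^{-1}=h^{-1}U_0k^{-1}$ contains $U_0$. Its annihilator is $\fU_g=k\,\fU_0h$, which has measure $q^{-aJ}$. Hence
\begin{equation}\label{eqsum}
\sum_{g\in\mathcal G}\vol(\fU_g)=(J+1)q^{-J}.
\end{equation}
We claim that, on the other hand,
\begin{equation}\label{equnion}
\vol\Big(\bigcup_{g\in\mathcal G}\fU_g\Big)\ll q^{-J}.
\end{equation}
If $\xi\in\fU_g$ is invertible, the columns of $\xi\varpi^{-c}$ span a sublattice of $\ent^a$ of index $q^i$ with $i\geq J$. By the Hermite normal form, the number of sublattices of index $q^i$ is the coefficient of $T^i$ in $\prod_{s=0}^{a-1}(1-q^sT)^{-1}$, which is $\ll q^{(a-1)i}$. The matrices whose columns lie in a given one have measure $q^{-ai}$. Summing over $i\geq J$ we obtain (\ref{equnion}).

Now let $S=U_t\mathcal GK/K$, with $t$ so large that $U_t$ contains every $gU_0g^{-1}$. Since $K\cap P=(K\cap M)(K\cap U)$, the sets $U_tgK/K$ are pairwise disjoint. So
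\[|S|=\sum_{g\in\mathcal G}[U_t:gU_0g^{-1}]=q^{abt}\sum_{g\in\mathcal G}\vol(\fU_g).\]
We have $\langle Sv\rangle=\langle U_tW\rangle$ with $W=\langle\mathcal Gv\rangle$. The vector $gv$ is fixed by $gU_0g^{-1}$, so $W\subset\pi^{U_0}$ and the image of $gv$ in $\pi_\xi$ is zero unless $\xi\in\fU_g$. Thus $d_W$ vanishes outside the union of the $\fU_g$, and it is at most $d_\pi$ almost everywhere. Lemma \ref{lemmalimit}, together with (\ref{eqsum}) and (\ref{equnion}), gives
\[\lim_{t\to\infty}\frac{\dim\langle Sv\rangle}{|S|}\ll\frac{d_\pi}{J+1}.\]
Since $d_\pi$ is finite and $J$ is arbitrary, the lemma follows.
\end{proof}

\begin{teor}\label{teorcrit}
Let $m\geq3$ and let $R$ be a field of characteristic different from $p$. Let $\pi$ be a representation over $R$ which is generated by a $K$-fixed vector and satisfies (\ref{eqgrowth}). Then along every BS-convergent sequence
\[\dim\Hom_G(\pi,\A_R(\Gamma))=o(N).\]
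If $m$ is odd, this dimension is $\ll_\pi|X_{\leq2t}|+N/t$ for every lattice and every $t\geq1$. In particular it is then $O(N/\log2N)$ for the congruence subgroups of remark \ref{rmkcong}.
\end{teor}
\begin{proof}
The first assertion follows from corollary \ref{coroldim} and lemmas \ref{lemmaodd} and \ref{lemmaeven}. For the set $S$ of lemma \ref{lemmaodd} we have $\beta\leq2t$ on $\widetilde S^{-1}\widetilde S$. So $E_S(|S|)\leq|X_{\leq2t}|$ by lemma \ref{lemmac}, and corollary \ref{coroldim} gives the second assertion.
\end{proof}

\begin{rmk}
The theorem is false for $m=2$. The complex Steinberg representation satisfies (\ref{eqgrowth}). Its multiplicity is the first Betti number of the quotient of the tree by $\Gamma$ when $\Gamma$ preserves the types of vertices, and this grows linearly.
\end{rmk}

To apply the theorem we use the following result of Henniart and Vign\'eras \cite[Theorems 1.3, 1.4 and 1.6]{HV}. Let $R$ be algebraically closed and let $\pi$ be irreducible. For a partition $\lambda$ of $m$, let $P_\lambda$ be the corresponding parabolic subgroup and put $d_\lambda=\sum_{i<i'}\lambda_i\lambda_{i'}$. Then there are integers $c_\pi(\lambda)$ such that
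\begin{equation}\label{eqHV}
\dim\pi^{K^j}=\sum_\lambda c_\pi(\lambda)\,|P_\lambda\bs G/K^j|
\end{equation}
for large $j$, and $c_\pi(1,\dots,1)\neq0$ if and only if $\pi$ is generic, that is, has a non-degenerate Whittaker model. The number $|P_\lambda\bs G/K^j|$ is a constant multiple of $q^{d_\lambda j}$. So (\ref{eqHV}) is a polynomial in $q^j$. Its degree $d(\pi)$ is the \emph{Gelfand--Kirillov dimension} of $\pi$, and $d(\pi)=m(m-1)/2$ exactly when $\pi$ is generic.

\begin{corol}\label{corolcrit}
Let $m\geq3$, let $R$ be algebraically closed of characteristic different from $p$ and let $\pi$ be irreducible with $d(\pi)\leq\lfloor m^2/4\rfloor$. Then $\dim\Hom_G(\pi,\A_R(\Gamma))=o(N)$ along every BS-convergent sequence. This holds in particular
\begin{enumerate}[$(a)$]
\item if $\pi$ is a subquotient of a representation induced from a character of a maximal parabolic subgroup;
\item if $m=3$ and $\pi$ is not generic.
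\end{enumerate}
\end{corol}
\begin{proof}
Choose $n$ such that $\pi^{K^n}\neq0$ and apply theorem \ref{teorcrit}. In case $(a)$, if the parabolic subgroup has type $(e,m-e)$, the exactness of $K^j$-invariants gives $d(\pi)\leq e(m-e)\leq ab$. In case $(b)$ we have $d(\pi)\leq2=ab$.
\end{proof}

\section{Division algebras over function fields}
In this last section we let the level grow at a second place. Theorem \ref{teorsing} then gives information on each individual form.

Let $\F$ be a global function field of characteristic $p$, with ring of adeles $\mathbb A$. Let $\mathbb D$ be a central division algebra over $\F$ whose degree $m$ is an odd prime different from $p$, and let $\mathbf G$ be the adjoint group of $\mathbb D^\times$. The quotient $Y=\mathbf G(\F)\bs\mathbf G(\mathbb A)$ is compact. We fix two distinct places $v,w$ at which $\mathbb D$ is split. We denote by $G_v$ and $G_w$ the corresponding local groups, by $K_v^j$ and $K_w^j$ their congruence subgroups, and by $q_w$ the cardinality of the residue field at $w$.

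Every irreducible constituent of $L^2(Y)$ is either of dimension one or tempered at $v$. Indeed, by the global Jacquet--Langlands correspondence \cite{BR} it corresponds to a discrete automorphic representation of $GL_m(\mathbb A)$ with the same component at $v$, and characters correspond to characters. Since $m$ is prime, the latter representation is cuspidal or of dimension one \cite{MW}. Cuspidal representations are tempered at every place \cite[Th\'eor\`eme VI.10]{Laf}.

\begin{lemma}\label{lemmaglobal}
Let $J$ be a compact open subgroup of the adelic points of $\mathbf G$ away from $v$ and $w$. For $j\geq1$, the $G_v$-space $Y/K_w^jJ$ is a finite disjoint union of quotients $\Gamma_i\bs G_v$. The $\Gamma_i$ are Ramanujan lattices, and their number does not depend on $j$.
\end{lemma}
\begin{proof}
By compactness there are finitely many $G_v$-orbits, and their stabilizers $\Gamma_i$ are discrete and cocompact. Each $\Gamma_i$ embeds both in $\mathbf G(\F)$ and in the pro-$p$-group $K_w^j$. An element of order $p$ of $\mathbf G(\F)$ would generate a subfield of $\mathbb D$ of degree $p$, which is impossible. So $\Gamma_i$ is torsion-free, and it is Ramanujan by the above.

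The number of orbits is the dimension of the $G_vK_w^jJ$-invariants in $L^2(Y)$. The trivial representation of $G_v$ is not tempered, so these invariants are spanned by characters. A character of $G_w$ has order dividing $m$, and so it is trivial on the pro-$p$-group $K_w^1$. The number is thus the same as for $j=1$.
\end{proof}

\begin{corol}\label{corolglobal}
Let $R$ be an algebraically closed field of characteristic different from $p$ and let $f:Y\to R$ be locally constant. Suppose that the representation of $G_v$ generated by $f$ has rank at most $r<\lfloor m/2\rfloor$. Then every irreducible subquotient $\sigma$ of the representation of $G_w$ generated by $f$ satisfies
\[d(\sigma)\leq4r(m-r).\]
In particular $\sigma$ is not generic if $8r(m-r)<m(m-1)$, which is the case when $r\leq m/8$.
\end{corol}
\begin{proof}
Choose $n$ and $J$ such that $K_v^nJ$ fixes $f$, and let $V$ be the representation of $G_w$ generated by $f$. Since $G_w$ commutes with $G_v$ and $J$, every element of $V$ is fixed by $K_v^nJ$ and generates a representation of $G_v$ of rank at most $r$. Hence $V^{K_w^j}$ embeds in $\bigoplus_i\A^r_R(\Gamma_i)^{K_v^n}$, with the notations of lemma \ref{lemmaglobal}.

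The covolume of each $\Gamma_i$ is $O([K_w^1:K_w^j])=O(q_w^{(m^2-1)j})$. Since $m$ is odd we have $ab=(m^2-1)/4$, and so $(m^2-1)\theta=4r(m-r)$. By theorem \ref{teorsing}$(b)$,
\[\dim\sigma^{K_w^j}\leq\dim V^{K_w^j}=O\big(j^Cq_w^{4r(m-r)j}\big),\]
where the first inequality holds because $K_w^j$ is a pro-$p$-group. We conclude by (\ref{eqHV}).
\end{proof}

\end{document}
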